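\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\kk}{\mathbf{k}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}

\title{Non-simplicity of infinite-dimensional automorphism groups of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an infinite-dimensional connected group of automorphisms of a complex variety is never simple as an abstract group, and that every uncountable simple group of automorphisms is linear. Both facts follow from a trichotomy valid in every dimension: a group of automorphisms is acylindrically hyperbolic, unless a normal subgroup of countable index preserves a fibration or lies in an algebraic group.
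\end{abstract}

\maketitle

\section*{Introduction}

Which simple groups can act on an algebraic variety? Simple algebraic groups do, and one looks for infinite-dimensional examples. The first candidate is the group of polynomial automorphisms of $\mathbb A^n$ with Jacobian $1$, whose Lie algebra is simple. For $n=2$ it has no proper non-trivial closed normal subgroup \cite{Bl}, yet V.~Danilov \cite{Da} showed that it is not simple as an abstract group. S.~Cantat and S.~Lamy \cite{CL} proved the non-simplicity of the plane Cremona group, and Cantat asked whether the group $\Bir(X)$ of a complex variety can be infinite-dimensional and simple \cite[\S1.2]{BY}.

For surfaces the corresponding question has been answered for all subgroups by C.~Urech. In the rational case his result is the following.

\begin{thm}[\cite{Ur}]
A simple subgroup of $\Bir(\mathbb P^2_\C)$ is isomorphic to a subgroup of $\mathrm{PGL}_3(\C)$.
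\end{thm}

Our aim is to treat groups of automorphisms in arbitrary dimension. Varieties are irreducible and defined over $\C$, and need not be affine or complete. Following C.~P.~Ramanujam \cite{Ra}, a group $\Gamma\subset\Aut(X)$ is \emph{connected} if it is a union of irreducible algebraic families containing the identity. Its \emph{dimension} is the supremum of the dimensions of such families, and if this is finite then $\Gamma$ is an algebraic group.

\begin{thm}\label{simple}
Let $\Gamma$ be a simple group of automorphisms of a variety of dimension $n$.
\begin{enumerate}
\item If $\Gamma$ is uncountable, it is isomorphic to a subgroup of a simple complex algebraic group of rank at most $n$.
\item If $\Gamma$ is connected, it is finite-dimensional.
\end{enumerate}
\end{thm}

Normal subgroups will come from the WPD property of M.~Bestvina and K.~Fujiwara \cite{BF}. Let a group act on a geodesic Gromov hyperbolic space. A loxodromic element $f$ is WPD if, for every point $x$ and every $r$, there is $m$ such that only finitely many elements move both $x$ and $f^mx$ by at most $r$. A group that has such an element and is not virtually cyclic is \emph{acylindrically hyperbolic} \cite{Os}.

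\begin{thm}[\cite{DGO}]\label{dgo}
An acylindrically hyperbolic group has proper non-trivial free normal subgroups, and is SQ-universal.
\end{thm}

We work with a class of groups that is stable under passing to the base of a fibration. Call $\Gamma\subset\Bir(X)$ \emph{pseudo-regular} if it preserves a set of divisorial valuations that differs by a finite set from the set of prime divisors of a smooth projective model (compare \cite{CC}). Groups of automorphisms are pseudo-regular. A \emph{fibration} is a subfield of $\C(X)$ containing $\C$, algebraically closed in $\C(X)$, of transcendence degree strictly between $0$ and $\dim X$. Here is our main result.

\begin{thm}\label{main}
A pseudo-regular group $\Gamma\subset\Bir(X)$ has a normal subgroup $\Gamma^\circ$ of at most countable index, containing all its connected subgroups, such that one of the following holds.
\begin{enumerate}
\item $\Gamma^\circ$ preserves a fibration.
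\item $\Gamma^\circ$ is contained in a connected algebraic subgroup of $\Bir(X)$.
\item $\Gamma$ is acylindrically hyperbolic.
\end{enumerate}
\end{thm}

The triangular group and the affine group of $\mathbb A^n$ show that the first two cases are needed. A $2$-transitive group preserves no fibration, so we obtain:

\begin{cor}
Let $G\subset\Aut(X)$ be connected, infinite-dimensional and $2$-transitive on a dense open set. Every group between $G$ and $\Aut(X)$ is acylindrically hyperbolic, hence SQ-universal.
\end{cor}

This applies to the polynomial symplectomorphisms of $\mathbb A^{2m}$, and to all infinitely transitive groups generated by one-parameter unipotent subgroups, such as those of \cite{AFKKZ,AKZ}.

Acylindrical hyperbolicity was known for $\Aut(\mathbb A^2)$ \cite{MO}, and for the tame automorphism groups of $\mathrm{SL}_2$ \cite{Ma} and of $\mathbb A^3$ \cite{LP}. These proofs use a tree or a $2$-complex built from a presentation of the group. The results of \cite{CL,Ur} use the intersection form of a surface. The quotients of higher Cremona groups in \cite{BLZ} come from special Sarkisov links, which an arbitrary subgroup need not involve. We keep from \cite{CL} the idea of studying very general elements, and from \cite{Dang} the use of Siu's inequality to compare degrees. The new step is a description of how the degree of an \emph{arbitrary} function varies along a generic product of elements. We show that growth at an intermediate rate would produce a linear system of bounded dimension and very large degree, and we exclude this by differentiating with respect to the parameters. The method says nothing about countable groups, nor about birational groups that are not pseudo-regular.

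Section~\ref{s1} gives a criterion for the WPD property in terms of a left-invariant metric. Section~\ref{s2} verifies it for the logarithm of the degree and proves Theorems~\ref{main} and~\ref{simple}.

\section{The WPD property for a left-invariant metric}\label{s1}

In this section $\Gamma$ is a group with a left-invariant metric $d$, which need not be geodesic.

\subsection{Constricting sequences}

Let $\beta\geq1$ be an integer. A sequence $(x_s)_{s\in\Z}$ in $\Gamma$ is \emph{$\beta$-constricting} if $d(x_s,x_{s+1})\leq\beta$ and there is a map $\pi\colon\Gamma\to\Z$ such that
\begin{enumerate}
\item[(a)] $d(g,x_s)\geq d(g,x_{\pi(g)})+|s-\pi(g)|-\beta$ for all $g$ and $s$;
\item[(b)] $d(g,h)\geq d(g,x_s)+d(x_s,h)-\beta$ whenever $\pi(g)+\beta\leq s\leq\pi(h)-\beta$.
\end{enumerate}
This is a metric form of the contraction property of \cite{Si}.

\begin{lemma}\label{fellow}
There is $r=r(\beta)$ with the following properties.
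\begin{enumerate}
\item If $|\pi(g)-\pi(h)|\geq2\beta$, then $d(g,h)\geq d(g,x_{\pi(h)})+d(x_{\pi(h)},h)-r$.
\item If $\gamma\in\Gamma$ and the diameter of $\{\pi(\gamma x_q):q\in\Z\}$ is large enough in terms of $\beta$ and $l$, then $d(\gamma x_q,x_{\pi(\gamma x_q)})\leq r$ for $l$ consecutive values of $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply (b) with $|s-\pi(h)|=\beta$. With (a), this gives $|\pi(g)-\pi(h)|\leq d(g,h)+O_\beta(1)$. Also $|\pi(x_s)-s|\leq\beta$ by (a).

For (2), put $z_q=\gamma x_q$ and choose $p<p'$ with $\pi(z_p)$ far from $\pi(z_{p'})$. The sequence $\pi(z_q)$ has bounded steps. So for $l$ consecutive $q\in[p+2\beta,p'-2\beta]$, the integer $\pi(z_q)$ is at distance at least $2\beta$ from $\pi(z_p)$ and $\pi(z_{p'})$. For such $q$ put $y=x_{\pi(z_q)}$. By (b), translated by $\gamma$, and by (1),
\[d(z_p,z_{p'})\geq d(z_p,z_q)+d(z_q,z_{p'})-\beta\geq d(z_p,y)+d(y,z_{p'})+2d(y,z_q)-O_\beta(1).\]
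The triangle inequality now bounds $d(y,z_q)$.
\end{proof}

\subsection{A criterion for the WPD property}

The next statement is a variant of \cite[Theorem H]{BBF}. As in A.~Lonjou's criterion for the infinite-dimensional hyperbolic space \cite{Lo}, finiteness is required for a single radius. It matters for us that this radius does not depend on the period $N$.

\begin{prop}\label{criterion}
Let $(x_s)$ be $\beta$-constricting, with $x_{s+N}=fx_s$ for some $f\in\Gamma$ and $N\geq1$. Suppose that, for some $m$, only finitely many $\gamma\in\Gamma$ satisfy $d(\gamma x_s,x_s)\leq2r(\beta)$ for $0\leq s\leq m$. Then $\Gamma$ is virtually cyclic or acylindrically hyperbolic.
\end{prop}

\begin{proof}
By (a), $s\mapsto x_s$ is a quasi-isometric embedding. Let $\Sigma$ be the set of $\gamma$ for which there are integers $i_0,\dots,i_m$ with $0\leq i_0<N$ and $d(\gamma x_s,x_{i_s})\leq r$. There are finitely many possible sequences $(i_s)$, so $\Sigma$ is finite by hypothesis.

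Let $E$ be the commensurator of $\langle f\rangle$. If $\{\pi(\gamma x_q)\}$ has large diameter, Lemma~\ref{fellow} gives more than $|\Sigma|$ integers $j$ with $\gamma f^j\in\langle f\rangle\Sigma$, and this forces $\gamma\in E$. Conversely, for $\gamma\in E$ the diameter is infinite, so $E\subset\langle f\rangle\Sigma\langle f\rangle$. A double coset in $E$ is a finite union of cosets. Hence $\langle f\rangle$ has finite index in $E$.

Regard each left coset $Y$ of $E$ as a copy of a Cayley graph of $E$. Let $\pi_Y(g)$ be the set of $y\in Y$ with $d(g,y)\leq d(g,Y)+1$. For points or cosets $g,h$, let $d_Y(g,h)$ be the diameter of $\pi_Y(g)\cup\pi_Y(h)$. By (a), $\pi_E(g)$ is uniformly close to $x_{\pi(g)}$. The previous paragraph and Lemma~\ref{fellow}(1) therefore give $\theta$ such that $\pi_Y(Z)$ has diameter at most $\theta$ for $Z\neq Y$, and such that $d_Y(g,h)>\theta$ implies $d(g,h)\geq d(g,Y)+1$. Thus
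\[d_Y(g,Z)>2\theta\quad\Longrightarrow\quad d(g,Z)\geq d(g,Y)+1.\]
In particular $d_Y(g,Z)$ and $d_Z(g,Y)$ never both exceed $2\theta$.

Suppose that $d_Y(g,h)$ and $d_Z(g,h)$ exceed $4\theta$, with $Y\neq Z$. We may assume $d_Y(h,Z)\leq2\theta$, and then $d_Y(g,Z)>2\theta$. So the numbers $d(g,Y)$, for $d_Y(g,h)>4\theta$, are $1$-separated in $[0,d(g,h)]$, and there are finitely many such $Y$.

We have checked the projection axioms (P0)--(P2) of \cite{BBF}. By \cite[Theorems A and B]{BBF}, $\Gamma$ acts on a quasi-tree containing the graphs $Y$ isometrically, with uniformly bounded nearest point projections between them. The element $f$ is loxodromic. If $\gamma$ moves $1$ and $f^j$ by a given bounded amount and $j$ is large, then $\gamma E$ has a large projection to $E$, so $\gamma\in E$. This leaves finitely many $\gamma$, so $f$ is WPD.
\end{proof}

\section{Application to automorphism groups}\label{s2}

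\subsection{Classes and degrees}

We view birational maps as automorphisms of $\C(X)$, acting on functions, forms, valuations and models. Given a pseudo-regular group, we choose $X$ smooth and projective of dimension $n$, so that the invariant valuations are the prime divisors of $X$ outside a simple normal crossing divisor $\partial$. We call these \emph{interior}, and say that all other divisorial valuations are \emph{at infinity}. Let $\PP$ be the group of all birational maps preserving this partition.

A \emph{class} is a numerical class of real divisors on a smooth projective model, identified with its pull-backs. We also use $\Lambda=(K_Y+\partial_Y)_Y$, where $Y$ runs over the models dominating $X$ on which the reduced divisor at infinity $\partial_Y$ has simple normal crossings. It is $\PP$-invariant, and on passing to a higher model it increases by an effective exceptional divisor. So the volume of $\Lambda+M$, for a class $M$, can be computed on any such $Y$ carrying $M$. We write $A\leq B$ if $B-A$ is pseudo-effective on all high enough models. For classes or numbers, $A\lesssim B$ means $A\leq cB$ for a constant $c>0$. Subscripts record additional dependence of constants.

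Fix a very ample divisor $\Theta$ on $X$. For $g\in\PP$ put $C_g=(g\Theta)^{n-1}$, and put $\deg A=A\cdot\Theta^{n-1}$. Siu's inequality \cite[2.2.15]{La} says that $A\leq n\,(A\cdot B^{n-1}/B^n)\,B$ for $A$ nef and $B$ nef and big. For such $A$ and $B$ it gives:
\begin{enumerate}
\item[(S1)] $A\lesssim(A\cdot C_g)\,g\Theta$;
\item[(S2)] if $A\lesssim B'$, $B\lesssim B'$ and $\vol(B')\lesssim B^n$, then $A\lesssim B$;
\item[(S3)] if $s$ is birational and $sB\lesssim B$, then $s^{-1}B\lesssim B$.
\end{enumerate}

A finite-dimensional space $V$ of rational functions or tensors defines a nef class, its moving part, which we also denote by $V$. If this class is big, then $V^n\geq1$ and $\dim V\leq V^n+n$. For a space of functions, put $V(v)=\max_{u\in V}(-v(u))$.

A \emph{system} is a finite-dimensional space of functions regular on $X\setminus\partial$ that contains $1$. Its class is the effective divisor $\sum_v V(v)\,v$, which is supported at infinity. Hence, with $D$ running over the components of $\partial$,
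\begin{equation}\label{degree}
V\cdot C_g=\sum_D\deg(D)\,V(gD),\qquad V\subset H^0(X,\deg(V)\partial).
\end{equation}
Let $\alpha_X(v)$ denote the log discrepancy. Since $\Lambda-K_X$ is the sum of the $\alpha_X(v)\,v$ over the valuations at infinity, and $\Lambda\cdot C_g$ does not depend on $g$,
\begin{equation}\label{disc}
\sum_D\deg(D)\,\alpha_X(gD)=(\Lambda-K_X)\cdot C_g\lesssim\Theta\cdot C_g.
\end{equation}

We use two further results.
\begin{enumerate}
\item[(R1)] \cite{BDPP,MM} The cone of movable curves of a smooth projective variety is dual to the pseudo-effective cone. If $A$ is nef, $\gamma$ is movable and $A\cdot\gamma<c\,(-K\cdot\gamma)$ with $c>0$, then the variety is covered by rational curves $\ell$ with $A\cdot\ell\leq2nc$.
\item[(R2)] \cite{Bo} If a set of rational vector fields has no non-constant rational first integral, then no proper subvariety through a very general point is tangent to all of them.
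\end{enumerate}

\subsection{Linear systems of bounded volume}

Let $S$ be a set of automorphisms of the field $\C(X)$. They preserve $\C$, but may act non-trivially on it. We say that $S$ is \emph{primitive} if it preserves no fibration. The next lemma adapts the differentiation method of \cite{ELK}, as used in \cite{HK,Na}.

\begin{lemma}\label{chain}
Let $S$ be primitive and let $A$ be a rational nef class. Let $(\ell_b,y_b)$ be an irreducible family of pointed integral curves, with the $y_b$ dense in $X$. Suppose that $wA\cdot\ell_b\leq\varepsilon\mult_{y_b}\ell_b$ for each word $w$ of length at most $n$ in $S^{\pm1}$ and general $b$. Then $A^n\leq(n\varepsilon)^n$.
\end{lemma}

\begin{proof}
The tangent cones at the marked points of the curves $w\ell_b$, for $|w|\leq j$, span a distribution. Let $\Phi_j$ be its field of rational first integrals. These fields are algebraically closed in $\C(X)$, we have $\Phi_0\neq\C(X)$, and $\Phi_{j+1}$ is the intersection of $\Phi_j$ with its images under $S^{\pm1}$. The sequence stabilizes by $j=n$ at an invariant field, so $\Phi_n=\C$.

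Let $Y$ be a model carrying $A$, and suppose $A^n>\mu^n$. For $k$ large and divisible, a dimension count gives an affine open $T\subset Y$ and a divisor $\mathcal D$ on $T\times Y$, in the pull-back of $|kA|$, with multiplicity at least $k\mu$ along the diagonal.

Let $Z\subsetneq T\times Y$ be irreducible and contain the diagonal. By (R2), its fibres $Z_t$ are not tangent to our distribution. So one of the families $w\ell_b$ has members, marked at general points of $Z$, that are not contained in $Z$. They sweep out an irreducible $Z'\supsetneq Z$. Since $Z'$ dominates $Y$, \cite[Proposition 2.3]{ELK} gives a divisor in the same linear system that does not contain $Z'$ and has multiplicity at least $\mult_Z\mathcal D-\mult_{Z'}\mathcal D$ along $Z$. Intersecting it with one of these curves, we get
\[\mult_Z\mathcal D-\mult_{Z'}\mathcal D\leq k\varepsilon.\]
At most $n$ such steps lead from the diagonal to $T\times Y$. Thus $\mu\leq n\varepsilon$.
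\end{proof}

\begin{prop}\label{reduction}
Suppose that $S$ is primitive and preserves the interior valuations, and that $\Lambda$ is not big. Let $M$ be a big non-negative combination of systems, with $sM\leq c_0M$ for all $s\in S$. Then there is $\lambda>0$ such that the space of bicanonical forms $U=H^0(2\Lambda+2\lambda M)$ is big and
\[\lambda M\lesssim U,\qquad sU\lesssim U\quad(s\in S),\qquad\vol(\Lambda+c\lambda M)\lesssim_c1\quad(c>0).\]
The implied constants depend only on $n$ and $c_0$, apart from the indicated dependence on $c$.
\end{prop}

\begin{proof}
Put $B_\lambda=\Lambda+\lambda M$, and let $\lambda_0\geq0$ be the infimum of the $\lambda$ for which $B_\lambda$ is big. For $\lambda>\lambda_0$ we have
\begin{equation}\label{double}
\lambda M\leq B_{2\lambda},\qquad sB_{2\lambda}\leq(1+2c_0)B_{2\lambda}.
\end{equation}
By Fujita approximation \cite[11.4.4]{La}, on some model $B_{2\lambda}$ is the sum of an effective class and a rational nef class $A$ with $A^n\geq\frac12\vol(B_{2\lambda})$. By (S2) and (S3), $s^{\pm1}A\lesssim A$. Lemma~\ref{chain} shows that the Seshadri constant $\varepsilon(A)$ at a very general point satisfies $\varepsilon(A)^n\gtrsim A^n$. So there is $v_0=v_0(n,c_0)$ such that $\vol(B_{2\lambda})\geq v_0$ implies $\varepsilon(A)>10n$.

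In that case $K+A/5$ is pseudo-effective by (R1). Then $\Lambda+\frac14B_{2\lambda}$ is big, and so is $B_{\lambda/2}$. It follows that $\vol(B_{2\lambda})<v_0$ for $\lambda$ close to $\lambda_0$; if $\lambda_0=0$, this holds instead by continuity of the volume. We can therefore choose $\lambda>\lambda_0$ with $\vol(B_{2\lambda})=v_0$.

On a high model $Y$, the integral divisor $K_Y+\partial_Y+\lceil2\lambda M\rceil$ is numerically the sum of $A$ and an effective divisor. Since $\varepsilon(A)>n+1$, Nadel vanishing \cite[9.4.8]{La} shows that its adjoint linear system separates $1$-jets at a very general point. Now $M$ is supported at infinity, so $\lceil2\lambda M\rceil\leq2\lambda M+\partial_Y$. The adjoint system is thus contained in $U$, and $U$ is big. The estimates follow from $U\leq2B_{2\lambda}$, $U^n\geq1$, \eqref{double} and (S2).
\end{proof}

\subsection{Algebraic families}

A \emph{family} $\A=(a_t)_{t\in T}$ is an algebraic family of elements of $\PP$ over an irreducible variety. We write $\A^k$ for the family of products of $k$ members. A family of the form $(b_sb_t^{-1})$ is called \emph{symmetric}. It contains the identity and is stable under inversion.

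Let $\A$ contain the identity. If the degrees in the group it generates are bounded, we call $\A$ \emph{bounded}. The closure of this group is then a connected algebraic group \cite{We}. Otherwise $\dim\A^k\to\infty$: once the dimension stops growing, the general members of all later powers lie in one fixed $\A^k$.

The \emph{vector fields} of $\A$ are the derivations $\dot a_ta_t^{-1}$, for $t$ general. They are regular outside $\partial$, and their first integrals are the $\A$-invariant functions. If these are constant, then $\A^n$ is \emph{transitive}, meaning that the images of a general point are dense. Indeed, the closures of the unions of the graphs of $\A^k$ form an increasing sequence of irreducible subsets of $X\times X$. It stabilizes by $k=n$, and (R2) applies to the fibres of the limit.

From now until \S\ref{end}, \emph{we fix a symmetric, primitive, unbounded family $\A$}, and constants may depend on it. For large $k$, the family $\A^k$ has $\C$-linearly independent vector fields $\xi_0,\dots,\xi_n$ such that $\xi_1,\dots,\xi_n$ is a basis over $\C(X)$. Fix a non-constant coordinate $\varphi$ of $\xi_0$ in this basis. By primitivity, $n$ of the translates of $\varphi$ under $\A^n$ are algebraically independent.

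For a space $V$, let $\A V$ be the span of the $a_tV$. For a system $V$ and a valuation $v$, we have $(\A V)(v)=(a_tV)(v)$ for general $t$. So $\deg\A V\lesssim\deg V$ by (S1).

\begin{lemma}
The divisor $\partial$ is big, and $\Lambda$ is not.
\end{lemma}

\begin{proof}
A family that preserves a big linear system is bounded. As $\A$ preserves every $H^0(m\Lambda)$, the second claim follows.

The function $\varphi$ is a ratio of two anticanonical sections regular outside $\partial$. Products of their translates span a big space $V\subset H^0(X\setminus\partial,-nK_X)$. If $\partial$ is not big, there is a movable class $\gamma\neq0$ on $X$ with $\partial\cdot\gamma=0$. Then
\[0<V\cdot\gamma\leq\A^kV\cdot\gamma\leq-nK_X\cdot\gamma\]
for all $k$. By (R1), applied on a model carrying $\A^kV$, there is a covering family of curves with $\A^kV\cdot\ell\leq2n(n+1)$. Lemma~\ref{chain} bounds $(\A^{k-n}V)^n$, hence $\dim\A^{k-n}V$, independently of $k$. So these spaces stabilize, and $\A$ is bounded, a contradiction.
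\end{proof}

We can thus fix a system $H$ that generates $\C(X)$. We have $H\lesssim\Theta\lesssim H$.

\begin{prop}\label{spread}
There is $J$ such that $\A^JV\cdot C_g\gtrsim\deg(V)\,(H\cdot C_g)$ for all systems $V$ and all $g\in\PP$.
\end{prop}

\begin{proof}
Assume $\deg V>0$. Choose $c\geq2$ with $\deg\A W\leq\frac c2\deg W$ for all systems $W$, and put
\[M=\frac1{\deg V}\sum_{j=0}^{J-1}c^{-j}\A^jV+2^{-J}H.\]
By (S1), $c^{-J}\A^JV/\deg V\lesssim2^{-J}H$. So $a_tM\lesssim M$, uniformly in $t$, $V$ and $J$. Let $\lambda$ and $U$ be given by Proposition~\ref{reduction}.

For a function $u$, let $h(u)$ be the degree of its polar divisor with respect to $U^{n-1}$. Choose algebraically independent ratios $u_1,\dots,u_n$ of elements of $U$. Each $\xi_i$ is the derivative at the identity of a curve $(b_s)$ in $\A^{2k}$, and $b_sU\lesssim U$. Differentiation at most doubles the polar divisor, so for general $s$
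\[h(\xi_iu_j)\leq2h(b_su_j)\lesssim U^n\lesssim1.\]
Cramer's rule gives $h(\varphi)\lesssim1$. By Siu's inequality the pencil defined by $\varphi$ is $\lesssim U$, and so are its translates under $\A^n$. The sum of $n$ of these is a fixed big class, so $H\lesssim U$. Therefore $\deg U\lesssim U^n\lesssim1$, and $\lambda\lesssim1$ because $\deg M\geq1$.

From $H\lesssim U\leq2\Lambda+2\lambda M$ we obtain $H\leq c_1\Lambda+c_2M$, with $c_1,c_2$ independent of $V$ and $J$. Fix $J$ with $c_22^{-J}\leq\frac12$. Intersecting with $C_g$ gives
\[H\cdot C_g\lesssim1+\A^JV\cdot C_g/\deg V.\]
This proves the claim when $H\cdot C_g$ is large. Otherwise $g^{\pm1}$ have bounded degree, and (S1) suffices.
\end{proof}

The next lemma is a form of Demailly's approximation by multiplier ideals.

\begin{lemma}\label{approx}
For every system $V$ and rational $q>0$, there is a system $W$ such that $|W\cdot C_g-qV\cdot C_g|\lesssim H\cdot C_g$ for all $g\in\PP$.
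\end{lemma}

\begin{proof}
Choose an integer $c$ such that $(c-n-1)\Theta+P$ is ample whenever $0\leq P\leq\partial$ coefficientwise. As $\partial$ is big, we can write $l\partial\sim K_X+c\Theta+E$ with $E$ effective. Put $V_X=\sum_DV(D)D$. Let $\mathfrak a$ be the base ideal of $V\subset H^0(V_X)$, and $\mathcal J$ the multiplier ideal of $\mathfrak a^q$. The sheaf $\mathcal O(\lceil qV_X\rceil+l\partial-E)\otimes\mathcal J$ is globally generated \cite[9.4.26]{La}. Let $W$ be spanned by its sections and $1$.

By the definition of $\mathcal J$ and subadditivity \cite[9.5.20]{La}, $qv(\mathfrak a)-\alpha_X(v)\leq v(\mathcal J)\leq qv(\mathfrak a)$. Hence
\[-v(E)\leq W(v)-qV(v)\leq(l+1)v(\partial)+\alpha_X(v).\]
We conclude by \eqref{degree} and \eqref{disc}.
\end{proof}

\subsection{The generic product}

Let $t_i$, $i\in\Z$, be independent generic points of $T$ over $\C$, and let $\Omega$ be an algebraic closure of the field they generate. For $I\subset\Z$, let $\kk_I\subset\Omega$ be the algebraic closure of $\C(t_i:i\in I)$. We now work over $\Omega$. The preceding results remain valid, since $\Omega\simeq\C$ over any countable field of definition.

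Put $a_i=a_{t_i}$, and define $g_i$ by $g_0=1$ and $g_i=g_{i-1}a_i$. Set
\[H_i=g_iH,\qquad d_i(V)=V\cdot C_{g_i},\qquad\Delta_k=\deg\A^kH=d_{\pm k}(H).\]
The sequence $\Delta_k$ increases to infinity, and $d_{i\pm k}(V)\lesssim\Delta_kd_i(V)$ by (S1). Conversely, suppose that the system $g_i^{-1}V$ is defined over a field over which $t_{i+1},\dots,t_{i+k}$ are independent and generic. Applying Proposition~\ref{spread} to the first $J$ of these letters gives
\begin{equation}\label{generic}
d_{i+k}(V)\gtrsim\Delta_kd_i(V).
\end{equation}

Choose $\sigma\in\Aut(\Omega/\C)$ with $\sigma t_i=t_{i+1}$, and let $\psi=a_1\sigma$ act on $\Omega(X)$. Then $\psi^i=g_i\sigma^i$, so $\psi$ shifts all indices by one. Since $\A$ is symmetric, $(g_{-i})$ is also a generic product. Each statement below therefore has shifted and mirror versions.

\begin{lemma}\label{descent}
A $\psi$-invariant fibration, or finite-dimensional space of rational vector fields, is defined over $\C$ and invariant under $\A$. In particular, $\{\psi\}$ is primitive.
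\end{lemma}

\begin{proof}
There is a smallest finite set $I$ such that the object is defined over $\kk_I$. Its images under $\sigma$ and $a_1^{-1}$ agree, so $(I+1)\cup\{1\}=I\cup\{1\}$. If $I$ were non-empty, we would have $\min I=1$ and $\max I=0$. So the object is defined over $\C$, and it is invariant under the generic member $a_1$.
\end{proof}

Let $\C\subset\kk\subset\Omega$ be algebraically closed. For a finite-dimensional subspace $V\subset\Omega\otimes_\kk\kk(X)$, let $\overline V$ be the smallest subspace defined over $\kk$ that contains it. A divisorial valuation $v$ of $\Omega(X)$ restricts on $\kk(X)$ to a multiple, possibly zero, of a divisorial valuation. Let $\bar v$ be the base change to $\Omega$ of this restriction, and put
\[\kappa(v)=\alpha_X(v)-\alpha_X(\bar v)\leq\alpha_X(v).\]
The number $\kappa(v)$ is unchanged if $X$ is replaced by another model defined over $\kk$.

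\begin{lemma}\label{derive}
We have $\kappa(v)\geq0$ and $\overline V(v)\leq V(v)+\kappa(v)\dim\overline V$.
\end{lemma}

\begin{proof}
Let $v$ and $V$ be defined over a finitely generated extension $\kk'$ of $\kk$, with transcendence basis $(s_j)$. Let $w_1,\dots,w_n\in\kk'(X)$ consist of a uniformizer of $v$ and lifts of a transcendence basis of its residue field over $\kk'$. The logarithmic differentials of $\mathcal O_v$ over $\kk$ form a free module with basis $dw_i/w_i$, $ds_j$. It contains $du/u$ for every $u\neq0$.

Choose $u_1,\dots,u_n\in\kk(X)$ in the same way for $\bar v$, or as any transcendence basis if $\bar v$ is trivial. The forms $du_i/u_i$, $ds_j$ span a submodule of colength
\[v\Big(\bigwedge\frac{du_i}{u_i}\Big/\bigwedge\frac{dw_i}{w_i}\Big)=\kappa(v),\]
where the wedge products are taken relative to $\kk'$. The derivation $\partial/\partial s_j$ that vanishes on $\kk(X)$ maps this submodule to $\mathcal O_v$. Hence $v(\partial u/\partial s_j)\geq v(u)-\kappa(v)$ for all $u$.

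A subspace stable under all these derivations is defined over $\kk$. So we pass from $V$ to $\overline V$ by adding derivatives at most $\dim\overline V$ times.
\end{proof}

We apply this on the model $g_iX$ with $\kk=\kk_{\leq i}$, that is, to the subfield $F_i=g_i(\kk_{\leq i}(X))$. We have $F_i\subset F_{i+1}=\psi F_i$. Write $V^{(i)}$ for the resulting space $\overline V$, and $\kappa_i(g)$ for the resulting sum $\sum_D\deg(D)\kappa(gD)$. By \eqref{disc} and Lemma~\ref{derive}, for every system $V$,
\begin{equation}\label{release}
0\leq\kappa_i(g)\lesssim H_i\cdot C_g,\qquad V^{(i)}\cdot C_g\leq V\cdot C_g+\kappa_i(g)\dim V^{(i)}.
\end{equation}
In particular $d_k(V^{(i)})=d_k(V)$ for $k\leq i$, since then $\kappa_i(g_k)=0$. If $V$ is defined over $F_j$ with $j\geq i$, we may replace $\kappa_i(g)$ by $\kappa_i(g)-\kappa_j(g)$ in the second inequality. To see this, apply the lemma to the valuations $\bar v$ formed with respect to $F_j$.

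\subsection{Degrees along the generic product}

The following proposition is the central step. A system whose degree does not decrease over one window grows at the maximal rate from then on.

\begin{prop}\label{growth}
For every large $L$ there is $\varepsilon_L>0$ such that every system $V$ with $d_{-L}(V)\geq d_0(V)$ satisfies $d_{-k}(V)\geq\varepsilon_L\Delta_kd_0(V)$ for all $k\geq0$.
\end{prop}

\begin{proof}
We may assume that $\deg V>0$ and $V=V^{(0)}$. For a system $W$ defined over $F_0$, put $\rho W=\psi(W^{(-1)})$, and extend $\rho$ term by term to combinations. Then $\rho^jW=\psi^j(W^{(-j)})$ is defined over $F_0$, and $d_{-k}(\rho^jW)=d_{-k-j}(W)$ for $k\geq0$. Choose $c\geq2$ with $\deg\rho W\leq\frac c2\deg W$ for all $W$, and put
\[M=\frac1{\deg V}\sum_{j=0}^{J'-1}c^{-j}\rho^jV+2^{-J'}H.\]
Until $J'$ is chosen, constants are independent of $J'$ and $V$.

We have $\deg M\lesssim1\leq d_{-L}(M)$. By (S1), $\psi M\leq\rho M\lesssim M$ and $\rho^LM\lesssim_LM$. With (S3) this gives
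\[M^{(-L)}=\psi^{-L}\rho^LM\lesssim_LM.\]
Apply Proposition~\ref{reduction} to $S=\{\psi\}$, obtaining $\lambda$ and $U$. We claim that $\lambda\lesssim_L1$.

The space $H^0(2\Lambda+2\lambda M^{(-L)})$ is defined over $F_{-L}$ and contains $U$. It is big of volume $\lesssim_L1$, so $\dim U^{(-L)}\lesssim_L1$. Divide by a bicanonical form defined over $F_{-L}$, and apply Lemma~\ref{derive} to each component of $\partial$. The pole orders of $U^{(-L)}$ along $\partial$ exceed those of $U$ by $O_L(1)$. Thus
\[\deg U^{(-L)}\leq2\lambda\deg M+O_L(1).\]
Let $\tau\in\Aut(\Omega/\kk_{\leq-L})$ exchange $(t_{-L+1},\dots,t_0)$ with $(t_1,\dots,t_L)$, and let it act on $\Omega(X)$ fixing $F_{-L}$. Then $\lambda\,\tau M\lesssim\tau U\leq U^{(-L)}$. Moreover \eqref{generic} applies to $\tau M$ with $i=-L$ and $k=L$, so $\deg\tau M\gtrsim\Delta_Ld_{-L}(M)\geq\Delta_L$. Altogether
\[\lambda\Delta_L\leq c'\lambda+O_L(1),\]
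with $c'$ independent of $L$. The claim follows as soon as $\Delta_L>c'$.

So $U$ is big, with $U^n\geq1$ and $\deg U\lesssim_L1$. By (S1) and (S2), $H\lesssim_LU$. Hence $H\leq c_1\Lambda+c_2M$, with $c_1,c_2$ depending only on $L$. Choose $J'$ with $c_22^{-J'}\leq\frac12$, and intersect with $C_{g_{-k}}$:
\[\Delta_k\lesssim_L1+\sum_{j<J'}\frac{d_{-k-j}(V)}{d_0(V)}\lesssim_L1+\frac{d_{-k}(V)}{d_0(V)}.\]
This proves the statement for large $k$. The remaining $k$ are covered by (S1).
\end{proof}

\begin{lemma}\label{convex}
For every large $L$, every system $V$ and every $g\in\PP$, the sequences $y_i=d_i(V)$ and $y_i=H_i\cdot C_g$ satisfy $y_{i-L}+y_{i+L}\geq10y_i$.
\end{lemma}

\begin{proof}
Take $i=0$. For the first sequence, fix $L_0$ as in Proposition~\ref{growth}. If $y_0\geq y_{L_0}$, apply that proposition at the index $L_0$. Otherwise apply its mirror version at $0$. In both cases $y_{-L}+y_L\gtrsim\Delta_Ly_0$.

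For the second sequence, Proposition~\ref{spread} gives $l$ with $\A^lH\cdot C_h\geq4H\cdot C_h$ for all $h$. Since $H_{j+l}^{(j)}=g_j\A^lH$, the refinement of \eqref{release} gives
\[4y_j\leq y_{j+l}+c\,(\kappa_j(g)-\kappa_{j+l}(g)),\qquad c=\dim\A^lH.\]
Put $z_s=y_{sl}-c\kappa_{sl}(g)$. Then $z_{s+1}-z_s\geq3y_{sl}\geq\eta|z_s|$ for a constant $\eta>0$. In particular $z_1\geq y_0$ or $z_0\leq-y_0$. In the first case $z_s\geq(1+\eta)^{s-1}y_0$ for $s\geq1$. In the second, $-z_{-s}\geq(1+\eta)^sy_0$ for $s\geq0$. So $(y_{-L}+y_L)/y_0$ tends to infinity with $L$, uniformly in $g$.
\end{proof}

Fix $L$ for which both Proposition~\ref{growth} and Lemma~\ref{convex} hold.

\begin{prop}\label{product}
There is $\nu$ with the following property. If a system $V$ and an element $g\in\PP$ satisfy $d_L(V)\geq d_0(V)$ and $H_{\nu L}\cdot C_g\geq H_{(\nu+1)L}\cdot C_g$, then
\[V\cdot C_g\gtrsim d_0(V)\,(H\cdot C_g).\]
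\end{prop}

\begin{proof}
Put $e_i=H_i\cdot C_g$. Lemma~\ref{convex} gives $e_{sL}\leq9^{-s}e_0$ for $0\leq s\leq\nu$. We shall choose a large integer $m$, then a large multiple $k$ of $L$, and then $\nu$ with $\nu L\geq l:=k+J$.

Assume $d_0(V)>0$, and let $W$ be given by Lemma~\ref{approx} for $q=m/d_0(V)$. By the mirror version of Proposition~\ref{growth}, there is a constant $c$ with
\[d_0(W)\leq m+c,\qquad d_k(W)\geq(\varepsilon_Lm-c)\Delta_k,\qquad W\cdot C_g\leq qV\cdot C_g+ce_0.\]

We enlarge $W$ twice. The system $W'=W^{(k)}$ has the same degree as $W$, so its dimension is $O_m(1)$. By \eqref{release},
\[W'\cdot C_g\leq W\cdot C_g+O_m(e_k).\]
Next let $W''$ be the smallest space containing $W'$ and defined over $g_l(\kk_{>l}(X))$. It lies in $g_lH^0(d_l(W')\partial)$, so its dimension is $O_{m,k}(1)$. The model $g_{\nu L}X$ is defined over the same subfield. Computing $\kappa$ on that model, we get from Lemma~\ref{derive} and \eqref{disc}
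\[W''\cdot C_g\leq W'\cdot C_g+O_{m,k}(e_{\nu L}).\]

The system $W_1=g_k^{-1}W'$ is defined over $\kk_{\leq k}$. The space $g_l^{-1}W''$ is defined over $\kk_{>l}$ and contains $(a_{k+1}\cdots a_l)^{-1}W_1$. These $J$ letters are generic over the compositum of the two fields, so $g_l^{-1}W''$ contains $\A^JW_1$. By Proposition~\ref{spread}, and since $e_0\lesssim\Delta_ke_l$,
\[W''\cdot C_g\gtrsim d_k(W)\,e_l\gtrsim(\varepsilon_Lm-c)\,e_0.\]
Combining these inequalities, we find a constant $c'>0$ such that
\[qV\cdot C_g\geq\big(c'(\varepsilon_Lm-c)-c-O_m(9^{-k/L})-O_{m,k}(9^{-\nu})\big)\,e_0.\]
Choosing $m$, $k$ and $\nu$ in this order makes the right side at least $e_0$.
\end{proof}

\begin{lemma}\label{finite}
For every $r$ there is $m$ such that only finitely many $\gamma\in\PP$ satisfy $d_i(\gamma H_i)\leq r$ for $0\leq i\leq m$.
\end{lemma}

\begin{proof}
Let $P_r$ be the set of $\gamma\in\PP$ with $\gamma H_i\subset g_iH^0(r\partial)$ for all $i\in\Z$. The condition for $i=0$ defines a constructible subset of $\mathrm{Hom}(H,H^0(r\partial))$, in which the other conditions are closed. So finitely many of them suffice. By \eqref{degree} and a shift of indices, it is enough to show that $P_r$ is finite.

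Suppose not. Consider the families that contain the identity and lie in some $P_{r'}$. One of them is non-constant, and this collection is stable under products and under conjugation by $\psi$. Its common invariant functions form a proper, $\psi$-invariant, relatively algebraically closed subfield of $\Omega(X)$. By Lemma~\ref{descent} this field is $\Omega$, so one of these families is transitive. Its vector fields span the generic tangent space, and for some $r''$ they lie in
\[\mathfrak w=\{\xi:\ \xi H_i\subset g_iH^0(r''\partial)\text{ for all }i\in\Z\}.\]
The space $\mathfrak w$ is finite-dimensional and $\psi$-invariant, hence $\A$-invariant by Lemma~\ref{descent}. By uniqueness for differential equations, a general member of $\A^k$ is determined by its action on $\mathfrak w$ and the image of one general point. So $\dim\A^k$ is bounded, a contradiction.
\end{proof}

\subsection{Proof of the main result}\label{end}

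We return to the field $\C$, and let $\Gamma\subset\PP$. Call a family \emph{thick} if the parameters $t$ with $a_t\in\Gamma$ are not contained in a countable union of proper subvarieties. Equivalently, they include a generic point over any countable field of definition. Products of thick families are thick. So the elements of $\Gamma$ that lie in a thick symmetric family form a normal subgroup $\Gamma^\circ$, which contains all connected subgroups.

The index of $\Gamma^\circ$ is at most countable. Otherwise, since $\PP$ is a countable union of families, some family meets uncountably many cosets. Such a family of minimal dimension is thick. But the elements of $\Gamma$ in a thick family lie in a single coset.

\begin{lemma}\label{choose}
If $\Gamma^\circ$ is primitive and lies in no connected algebraic group, then some thick symmetric family is primitive and unbounded.
\end{lemma}

\begin{proof}
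The thick symmetric families form a directed set. As $\Gamma^\circ$ has only constant invariant functions, one of them, $\A$, is transitive. Fix a general point $x$. An $\A$-invariant fibration defines a foliation that is smooth at $x$ and determined by its tangent space there.

For $g\in\Gamma^\circ$, consider the differentials at $x$ of the maps $a^{-1}ga'$ that fix $x$, where $a,a'\in\A$ and each factor is a local isomorphism at the relevant point. An $\A$-invariant fibration is $g$-invariant exactly when its tangent space at $x$ is stable under these differentials. Their span in $\mathrm{End}(T_xX)$, over all $g$, is attained with finitely many $g$. So any thick symmetric family containing $\A$ and these elements is primitive.

Suppose that all primitive thick symmetric families are bounded. Each then generates a dense subgroup of a primitive connected algebraic group $G$. A non-trivial connected normal subgroup of $G$ has an open orbit. If one of these is commutative, the stabilizer of a general point acts faithfully on its Lie algebra, and $\dim G\leq n+n^2$. Otherwise $G$ is semisimple of rank at most $n$. So $\dim G$ is bounded, and a group $G$ of maximal dimension contains $\Gamma^\circ$. This is a contradiction.
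\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume that (1) and (2) fail, and take $\A$ as in Lemma~\ref{choose}. Let $\kk_*\subset\C$ be a countable algebraically closed field of definition of $X$, $\partial$, $\Theta$, $H$ and $\A$. For a large $N$, choose $NL$ members of $\A\cap\Gamma$ whose parameters are independent and generic over $\kk_*$. Repeat them periodically to get $(b_i)_{i\in\Z}$, and define
\[x_0=1,\qquad x_{s+1}=x_s\,b_{sL+1}\cdots b_{sL+L}.\]
Then $x_{s+N}=fx_s$, with $f=x_N$.

Any $NL$ consecutive $b_i$ are the images of consecutive generic letters $a_i$ under an isomorphism $\Omega\to\C$ over $\kk_*$. Lemma~\ref{convex} and Proposition~\ref{product} each involve a bounded number of letters. So, once $N$ is large, they and their mirror versions hold at every point of our sequence, with constants independent of $N$.

Put $\delta(g,h)=gH\cdot C_h$. This is a positive integer, it is left-invariant, and $\delta(g,h)\lesssim\delta(g,g')\delta(g',h)$ by (S1). So for a large constant $c$, the formula
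\[d(g,h)=\log\delta(g,h)+\log\delta(h,g)+c\qquad(g\neq h)\]
defines a left-invariant metric on $\Gamma$.

Let $\pi(g)$ minimize $s\mapsto\delta(g,x_s)$, and let $\pi'(g)$ minimize $s\mapsto\delta(x_s,g)$. By Lemma~\ref{convex}, each of these sequences is multiplied by at least $9$ at every step away from its minimum, except possibly the first. Proposition~\ref{product} and its mirror version, applied to $V=gH$, give
\[\delta(g,h)\gtrsim\delta(g,x_s)\,\delta(x_s,h)\]
whenever $\pi(g)\leq s<\pi'(h)-\nu$ or $\pi'(h)+\nu<s\leq\pi(g)$. Taking $h=g$ shows that $|\pi-\pi'|$ is bounded. Conditions (a) and (b) follow. Thus $(x_s)$ is $\beta$-constricting, with $\beta$ independent of $N$.

If $d(\gamma x_s,x_s)\leq2r(\beta)$ on an interval, then $\delta(\gamma y,y)$ is bounded, independently of $N$, at all intermediate partial products $y$. Lemma~\ref{finite} provides a length of interval, also independent of $N$, that leaves finitely many such $\gamma$. Take $N$ larger than this length. Proposition~\ref{criterion} now applies, and $\Gamma$ is not virtually cyclic because it is uncountable.
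\end{proof}

\begin{proof}[Proof of Theorem~\ref{simple}]
(1) We prove the statement for all pseudo-regular groups, by induction on $n$. Since $\Gamma$ is simple and uncountable, $\Gamma=\Gamma^\circ$. By Theorems~\ref{dgo} and~\ref{main}, it lies in a connected algebraic group $G$ or preserves a fibration $F$. In the first case, Chevalley's structure theorem shows that $\Gamma$ embeds in a simple quotient of the affine part of $G$. That quotient has rank at most $n$, because a torus acting faithfully on $X$ has dimension at most $n$.

In the second case, choose a model on which the fibration is a morphism $X\to Z$. The action of $\Gamma$ on $F$ is faithful or trivial. Suppose it is faithful. It preserves the set of non-trivial restrictions of interior valuations, and up to scaling this set differs finitely from the set of prime divisors of $Z$. So the action on $Z$ is pseudo-regular. Suppose it is trivial. Then $\Gamma$ acts faithfully on the geometric generic fibre, a variety over $\overline F\simeq\C$, and preserves the divisors lying over horizontal interior divisors. This action is again pseudo-regular. In both cases the induction hypothesis applies.

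(2) We use induction on $n$ again. If $\Gamma$ has a non-constant invariant rational function, the closure of a general orbit is a proper irreducible subvariety. The action on it is non-trivial, hence faithful, and the induction hypothesis bounds the dimensions of the families in $\Gamma$.

Otherwise let $F\neq\C$ be a minimal invariant subfield that is algebraically closed in $\C(X)$. The action on $F$ is faithful, primitive and pseudo-regular. By Theorems~\ref{dgo} and~\ref{main}, its image lies in an algebraic group $G$. A general part of any family in $\Gamma$ maps algebraically and injectively to $G$, so $\dim\Gamma\leq\dim G$.
\end{proof}

\end{document}
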